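\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\vol}{vol}

\title[Shifted norm forms and shifted primes]{Prime values of shifted norm forms and roots of congruences modulo shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N32; Secondary 11J71, 11N36, 11R47}

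\begin{document}
\begin{abstract}
We prove the Bateman--Horn conjecture for the polynomials $N(x)+a$, where $N$ is any full norm form of degree $n$ in $n$ variables and $a\neq0$. For norm forms of fields we also find the order of magnitude of the number of primes represented, which extends a theorem of Iwaniec from $n=2$ to every degree. As an application we show that the roots of any irreducible polynomial of degree at least two are equidistributed modulo shifted primes. The proofs combine Hecke characters and sieve bounds with a recent bilinear estimate of Hughes.
\end{abstract}

\maketitle

\section{Introduction}
Let $F\in\Z[x_1,\dots,x_n]$ be irreducible. For a prime $\ell$ let $\omega(\ell)$ be the proportion of $x\in(\Z/\ell\Z)^n$ with $F(x)=0$. The conjecture of Bateman and Horn \cite{BH}, in its form for several variables, predicts that for large boxes $\B\subseteq\R^n$
\begin{equation}\label{BH}
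\sum_{x\in\B\cap\Z^n}\Lambda(\abs{F(x)})=(\mathfrak S(F)+o(1))\vol(\B),\qquad \mathfrak S(F)=\prod_\ell\frac{1-\omega(\ell)}{1-1/\ell}.
\end{equation}
Here $\Lambda$ is the von Mangoldt function, with $\Lambda(0)=0$. For a general polynomial the circle method gives \eqref{BH} when $n$ is exponentially large in terms of the degree, see Destagnol and Sofos \cite{DS}.

We study a family in which the number of variables equals the degree. Let $K=K_1\times\dots\times K_r$ be a product of number fields, of total degree $n\geq2$, and let $N:K\to\Q$ be the norm. Choose a $\Q$-basis $\alpha_1,\dots,\alpha_n$ of $K$ and an element $\alpha_0\in K$. We call $F\in\Z[x_1,\dots,x_n]$ a \emph{shifted norm form} if
\begin{equation}\label{def:F}
F(x)=c\,N(\alpha(x))+a,\qquad \alpha(x)=\alpha_0+x_1\alpha_1+\dots+x_n\alpha_n,
\end{equation}
for some non-zero $a,c\in\Q$.

\begin{example}[Norm forms without a shift]
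If $K$ is a field and we allow $a=0$, then prime values of $F$ come from prime ideals of $K$, and these are counted by the theorems of Hecke \cite{Hecke} and Mitsui \cite{Mitsui}. Heath-Brown \cite{HB} and Maynard \cite{Maynard} treated certain norm forms in fewer variables than the degree. All these results depend on the fact that a factorisation of $F(x)$ lifts to a factorisation of an ideal. This is no longer so when $a\neq0$.
\end{example}

\begin{example}[Two variables]
A quadratic polynomial in two variables is a shifted norm form as soon as it is irreducible over $\mathbb C$ and its quadratic part is non-degenerate. For $x_1^2+x_2^2+1$ the prime values were counted, with multiplicity, by Linnik's dispersion method \cite{Linnik, Bredikhin}. Iwaniec \cite{Iwaniec} dealt with all quadratic polynomials in two variables. When $K$ is a quadratic field he proved, under the obvious necessary conditions, that $F$ represents $\asymp Y/(\log Y)^{3/2}$ primes up to $Y$. These arguments use primes in progressions to moduli of size about $Y^{1/2}$, which is not enough for general fields of higher degree.
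\end{example}

\subsection{Main results}
Throughout, $p$ and $\ell$ denote primes, $\e>0$ is arbitrary, and a box is a product of intervals. Implied constants may depend on all fixed data.

\subsubsection{Counting with multiplicity}
Our first result proves \eqref{BH} for all shifted norm forms, including in boxes that are small compared with their distance from the origin.

\begin{thm}\label{thm:BH}
Let $F$ be a shifted norm form and fix $D\geq0$. For every box $\B\subseteq[-X,X]^n$ whose sides have length at least $X(\log X)^{-D}$ we have
\[
\sum_{x\in\B\cap\Z^n}\Lambda(\abs{F(x)})=\mathfrak S(F)\vol(\B)+O\left(\frac{\vol(\B)}{(\log X)^{1/2-\e}}\right).
\]
The product $\mathfrak S(F)$ converges absolutely, and it is positive unless $F$ has a fixed prime divisor.
\end{thm}

There is no condition on the Galois group, the class number or the signature. In particular, for every number field there are infinitely many primes $p$ such that $p-1$ is the norm of an algebraic integer. For $K=\Q^n$ the theorem counts the primes $x_1x_2\cdots x_n+1$ with all $x_i$ of about the same size.

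\begin{rem}
Multiplicative functions at shifted primes have recently become accessible through the dilation graphs of \cite{OpenAI}. Hu, L\"u, Wang and Wu \cite{HLWW} solved the Titchmarsh problem for the higher divisor functions, and Jiang, Lau and L\"u \cite{JLL} found the asymptotic number of primes of the form $x_1^2+x_2^2+1$. The work closest to ours is that of Hughes \cite{Hughes}, who compares shifted primes with shifted sifted integers against any divisor-bounded multiplicative function. This covers the number of ideals of a given norm. It does not cover the number of lattice points of a given norm in a box, which is not multiplicative.
\end{rem}

\subsubsection{Counting without multiplicity}
Now let $K$ be a field, and let $\delta_K$ be the density of the primes that have a prime ideal factor of degree one in $K$. If $K/\Q$ is Galois then $\delta_K=1/n$.

\begin{thm}\label{thm:order}
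Let $F$ be a shifted norm form attached to a field $K$. Assume that $F$ has no fixed prime divisor and that its part of degree $n$ takes a positive value. Then
\[
\#\{p\leq Y: p\in F(\Z^n)\}\asymp\frac{Y}{(\log Y)^{2-\delta_K}}.
\]
\end{thm}

For $n=2$ this is the theorem of Iwaniec. As a cubic example, the polynomial $x_1^3+2x_2^3+4x_3^3-6x_1x_2x_3+1$ represents $\asymp Y/(\log Y)^{4/3}$ primes up to $Y$.

\subsubsection{Roots of congruences}
Let $f\in\Z[t]$ be irreducible of degree $n\geq2$, and let $\rho(m)$ be the number of its roots modulo $m$. Hooley \cite{Hooley} proved that the fractions
\begin{equation}\label{roots}
t/m\in\R/\Z,\qquad f(t)\equiv0\bmod m,
\end{equation}
are equidistributed as $m$ runs over all positive integers. See \cite{KS} for a generalisation. For quadratic $f$ one may restrict to prime $m$ \cite{DFI, Toth}. Pollack \cite{Pollack} proved equidistribution over the moduli $m=p-1$ for the polynomial $f=t^2+1$. We prove it for every polynomial and every shift.

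Let $\mathcal D(m)$ be the discrepancy of the $\rho(m)$ points \eqref{roots}, with $\mathcal D(m)=0$ if there are none, and put $\rho(m)=0$ for $m\leq0$. Let $\Delta$ be twice the product of the leading coefficient and the discriminant of $f$. For $\sigma$ in the Galois group $G$ of $f$, let $\operatorname{fix}(\sigma)$ be the number of roots fixed by $\sigma$, and put
\[
\eta=1-\frac1{\abs G}\sum_{\sigma\in G}\sqrt{\operatorname{fix}(\sigma)}.
\]
Since $\operatorname{fix}$ has mean $1$ and is not constant, we have $0<\eta<1$.

\begin{thm}\label{thm:roots}
Let $\nu\neq0$ be an integer, and assume that $\rho(p_0+\nu)>0$ for at least one prime $p_0\nmid\nu\Delta$. Then
\begin{align}
\sum_{p\leq Y}\rho(p+\nu)&\asymp\frac Y{\log Y},\label{root-count}\\
\sum_{p\leq Y}\rho(p+\nu)\mathcal D(p+\nu)&\ll\frac{Y}{(\log Y)^{1+\eta-\e}}.\label{root-disc}
\end{align}
In particular the fractions \eqref{roots} are equidistributed as $m$ runs over the shifted primes $p+\nu$.
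\end{thm}

If the hypothesis fails, then only finitely many of the moduli $p+\nu$ have a root.

\begin{rem}
Our one non-classical input is Theorem \ref{hughes} below, which we quote from the recent preprint \cite{Hughes}. Theorem \ref{thm:BH} and the lower bounds in Theorem \ref{thm:order} and \eqref{root-count} depend on it. The upper bounds and \eqref{root-disc} do not.

That theorem needs weights which are multiplicative in one short variable. We obtain such weights by expanding the lattice point count in Hecke characters. The points to which it does not apply are then bounded by sieving the lattice itself, so nothing is lost to the number of characters. The division of the integers into marked and unmarked ones is taken from \cite{Hughes}. For \eqref{root-disc} we adapt the factorisation argument of Hooley \cite{Hooley}. Bounding Weyl sums at shifted primes in absolute value, by a sieve for multiplicative functions, was done in quadratic cases by Pollack \cite{Pollack} and by Petridis and Risager \cite{PR}.

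Section \ref{sec:tools} collects the analytic tools. Theorems \ref{thm:BH} and \ref{thm:order} are proved in Section \ref{sec:norm}, and Theorem \ref{thm:roots} in Section \ref{sec:roots}.
\end{rem}

\section{Sieve bounds and bilinear sums}\label{sec:tools}
We write $\tau_k$ for the $k$-fold divisor function. The fundamental lemma of the sieve will be used in the following form.

\begin{lem}\label{sieve}
Fix $n,C\geq1$. Let $\B\subseteq\R^n$ be a box with sides of length at least $X^{1/2}$, and let $z=X^{1/s}\geq2$ with $s\geq12$. For each $\ell\leq z$ let $\Omega_\ell\subseteq\Z^n$ be a union of residue classes modulo $\ell^2$, of density $\theta(\ell)\leq C/\ell$. Then the number of $x\in\B\cap\Z^n$ lying in no $\Omega_\ell$ is
\[
\vol(\B)\,V\,\bigl(1+O(e^{-s/12}+X^{-1/5})\bigr),\qquad V=\prod_{\ell\leq z}(1-\theta(\ell)).
\]
The implied constant depends only on $n$ and $C$.
\end{lem}
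\begin{proof}
If some $\theta(\ell)$ equals $1$, both sides vanish. Otherwise $1-\theta(\ell)\geq\max(\ell^{-2n},1-C/\ell)$, so the sieve has bounded dimension and $V\gg(\log X)^{-C}$. For squarefree $d\leq X^{1/12}$, the number of points in all the $\Omega_\ell$ with $\ell\mid d$ is
\[
\vol(\B)\prod_{\ell\mid d}\theta(\ell)+O(\vol(\B)d^2X^{-1/2}).
\]
The errors add up to $O(\vol(\B)X^{-1/4})$, and we apply \cite[Lemma 6.3]{IK} with level $X^{1/12}$.
\end{proof}

The next bound is of the type proved by Nair and Tenenbaum \cite[Thm 3]{NT}. In this form it is a special case of \cite[Thm 1.1]{Pollack}.

\begin{thm}\label{NT}
Fix integers $C,u\geq1$ and $\nu\neq0$. Uniformly for multiplicative functions $g$ with $0\leq g\leq\tau_C$,
\[
\sum_{\substack{p\leq Y\\ up+\nu\geq1}}g(up+\nu)\ll\frac Y{\log Y}\exp\Bigl(\sum_{\ell\leq Y}\frac{g(\ell)-1}{\ell}\Bigr).
\]
\end{thm}

We say that a bounded function $b(\ell)\geq0$ has \emph{mean} $b$ if
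\[
\sum_{\ell\leq y}\frac{b(\ell)}\ell=b\log\log y+\text{constant}+O\Bigl(\frac1{\log y}\Bigr).
\]
By Chebotarev's theorem this holds whenever, for all large $\ell$, $b(\ell)$ is a class function of the Frobenius element in a fixed Galois group. The mean is then the average over the group.

To state the estimate of Hughes we fix parameters
\[
\beta\geq2,\qquad 0<\vartheta<1/2,\qquad 0<\kappa<\min(\vartheta,(1-2\vartheta)/3).
\]
For large $Y$ put $t_1=(\log Y)^\kappa$ and $t_{i+1}=8\beta t_i$, and let $J$ be maximal with $\beta t_J\leq(\log Y)^\vartheta$. The \emph{bands} are the sets of primes
\[
\mathcal P_i=\{\ell: e^{t_i}<\ell\leq e^{\beta t_i}\},\qquad 1\leq i\leq J.
\]
Then $J\ll\log\log Y$ and
\begin{equation}\label{eta0}
\beta^{-J}\ll(\log Y)^{-\eta_0},\qquad \eta_0=(\vartheta-\kappa)\frac{\log\beta}{\log8\beta}.
\end{equation}
The parameters can be chosen so that $\eta_0$ is as close to $1/2$ as we wish. For $T\subseteq\{1,\dots,J\}$ let $\mathcal A_T$ be the set of products of one prime from each $\mathcal P_i$ with $i\in T$. Finally put
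\[
\Lambda_w(m)=\prod_{\ell\leq w}\frac{\ell}{\ell-1}\mathbf 1_{\ell\nmid m}.
\]

\begin{thm}[Hughes {\cite[Thm 12 and (2.2)]{Hughes}}]\label{hughes}
For every $A>0$ there are an integer $J_0\geq1$ and a number $B\geq1$ with the following property. Fix integers $u\geq1$ and $\nu\neq0$, and let $w=(\log Y)^B$. Then
\[
\sum_{Y<m\leq2Y}(\Lambda(m)-\Lambda_w(m))\sum_{\substack{dh=um+\nu\\ d\in\mathcal A_T}}\lambda(d)\gamma(h)\ll\frac Y{(\log Y)^A},
\]
uniformly over all sets $T$ of size $J_0$, all multiplicative $\lambda$ with $\abs{\lambda(\ell)}\leq1$, and all functions $\gamma$ with $\abs\gamma\leq1$.
\end{thm}

Theorem 12 of \cite{Hughes} is the case $u=1$, and we need no other case when the number $a$ in \eqref{def:F} is an integer.

Call a positive integer \emph{marked} if it has prime factors in at least $J_0$ bands. Let $\omega_i(h)$ be the number of primes of $\mathcal P_i$ dividing $h$, and put
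\[
\psi_T(h)=\prod_{i\in T}\frac1{1+\omega_i(h)}\prod_{\substack{i\notin T\\ i<\max T}}\mathbf 1_{\omega_i(h)=0}\in[0,1].
\]
If $k$ is not divisible by the square of a band prime, then, as in \cite[Lemma 14]{Hughes},
\begin{equation}\label{marks}
\mathbf 1_{k\text{ marked}}=\sum_{\abs T=J_0}\ \sum_{\substack{dh=k\\ d\in\mathcal A_T}}\psi_T(h).
\end{equation}
Indeed, only the set $T$ of the first $J_0$ bands containing a prime factor of $k$ can contribute. For this set there are $\prod_{i\in T}\omega_i(k)$ terms, each equal to the reciprocal of that number.

\section{The case of norm forms}\label{sec:norm}
In this section $F$ is as in \eqref{def:F}, $X$ is large, and $L=\log X$. Sums over $x$ run over integer points.

\subsection{The ring of integers and the local densities}
Let $\OO$ be the product of the rings of integers of the $K_i$. By an ideal we mean one that is non-zero in every factor. The number $r_K(k)$ of integral ideals of norm $k$ is at most $\tau_n(k)$, and $r_K(\ell)$ has mean $r$.

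After rescaling the $\alpha_i$ and $c$ we may assume that $\alpha_0,\dots,\alpha_n\in\OO$. Let $q$ be the index of $\Z\alpha_1+\dots+\Z\alpha_n$ in $\OO$, so that $\alpha(\Z^n)$ is a union of classes modulo $q\OO$. Let $u$ be the denominator of $a$, and put $\nu=-ua$ and $v=uc$. Then
\begin{equation}\label{linear}
uF(x)+\nu=vN(\alpha(x)).
\end{equation}
We write $k(x)=\abs{N(\alpha(x))}$. A prime is \emph{bad} if it divides $2u\nu q$, the discriminant of some $K_i$, or the numerator or denominator of $v$. All other primes are \emph{good}.

For good $\ell$ the map $x\mapsto\alpha(x)$ identifies $(\Z/\ell^j\Z)^n$ with $\OO/\ell^j\OO$. Moreover $\ell\mid F(x)$ exactly when $N(\alpha(x))$ is congruent to the non-zero residue $\nu/v$. In particular $\ell$ cannot divide both $F(x)$ and $k(x)$. The norm $(\OO/\ell\OO)^\times\to(\Z/\ell\Z)^\times$ is a surjective homomorphism, so
\begin{equation}\label{omega}
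\omega(\ell)=\frac1{\ell-1}\prod_{\mathfrak l\mid\ell}\Bigl(1-\frac1{N\mathfrak l}\Bigr)=\frac1\ell+O\Bigl(\frac1{\ell^2}\Bigr).
\end{equation}
This proves the claims about $\mathfrak S(F)$ in Theorem \ref{thm:BH}. It also shows that a good prime is never a fixed divisor of $F$.

If two points of $[-X,X]^n$ give generators of the same ideal, their quotient is a unit with all conjugates of size $X^{O(1)}$. There are $O(L^n)$ such units. Hence, for $k\geq1$,
\begin{equation}\label{multiplicity}
\#\{x\in[-X,X]^n: k(x)=k\}\ll\tau_n(k)L^n.
\end{equation}
Also $k(x)=0$ for only $O(X^{n-1})$ points. It follows that
\begin{equation}\label{powers}
\sideset{}{'}\sum_{x\in[-X,X]^n}\Lambda(\abs{F(x)})\ll X^{n-1/2},
\end{equation}
where the sum is over those $x$ for which $\abs{F(x)}$ is not a prime exceeding $X^{1/12}$. By Lemma \ref{sieve} and \eqref{omega}, every box $\B\subseteq[-X,X]^n$ with sides of length at least $X^{1/2}$ therefore satisfies
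\begin{equation}\label{upper}
\sum_{x\in\B}\Lambda(\abs{F(x)})\ll\vol(\B)+X^{n-1/2}.
\end{equation}

Fix $E\geq2$. We call a box $\B\subseteq[-X,X]^n$ \emph{regular} if its sides have length between $XL^{-E}$ and $2XL^{-E}$, and
\[
\abs{\sigma(\alpha(x))}\geq XL^{1-E}
\]
for all real $x\in\B$ and all $n$ homomorphisms $\sigma:K\to\mathbb C$. On such a box $\abs F\gg X^nL^{-nE}$, and $F$ varies by a factor $1+O(1/L)$. So there is a number $Y$ with
\[
Y<\abs{F(x)}\leq2Y\ \text{ on }\B,\qquad Y\ll X^n,\qquad\log Y\asymp L.
\]
The bands, the marked integers and $w$ will always refer to this $Y$. All band primes are good, and they are of size $X^{o(1)}$.

\subsection{Separating variables with Hecke characters}
Put $K_\R=K\otimes\R$, and let $I$ be the group of fractional ideals coprime to $q$. Consider
\[
\mathcal C=\bigl(K_\R^\times\times(\OO/q\OO)^\times\times I\bigr)\big/\{(y,\ y\bmod q,\ y^{-1}\OO): y\in K^\times\text{ coprime to }q\}.
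\]
It contains the open subgroup $\mathcal C_0=(K_\R^\times\times(\OO/q\OO)^\times)/\OO^\times$, and the quotient is the ideal class group. So $\mathcal C$ is an abelian Lie group of dimension $n$ with finitely many components. Its dual $\widehat{\mathcal C}$ is the product of a finite group with $\R^j\times\Z^{n-j}$ for some $j$, and we write $\|\xi\|$ for the Euclidean length of the second component of $\xi$. Each $\xi\in\widehat{\mathcal C}$ gives a Hecke character $\xi(\fd)=\xi(1,1,\fd)$ of $I$.

\begin{lem}\label{separation}
Let $\B$ be regular and $H\geq1$. Let $\Phi$ be a smooth function on $K_\R$, supported in $\alpha(\B)$, whose partial derivatives of order $j$ are $O((H/X)^j)$ for $0\leq j\leq n+1$. For an integral ideal $\fn$ put
\[
W(\fn)=\sum_{x:\ \alpha(x)\OO=\fn}\Phi(\alpha(x)).
\]
There is a positive measure $\mu$ on $\widehat{\mathcal C}$ of mass $O(H^{n+1})$, and for every integral ideal $\fh$ a continuous function $c_\fh$ with $\abs{c_\fh}\leq1$, such that
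\[
W(\fd\fh)=\int_{\widehat{\mathcal C}}\xi(\fd)\,c_\fh(\xi)\,d\mu(\xi)
\]
for all integral $\fd\in I$.
\end{lem}
\begin{proof}
Let $\Psi$ be the indicator function of $\alpha(\Z^n)$ on $\OO/q\OO$, and define
\[
\Theta_\fh(t,s,\fd)=\sum_{\substack{y\in K^\times\\ y\OO=\fd\fh}}\Phi(ty)\Psi(sy),\qquad(t,s,\fd)\in K_\R^\times\times(\OO/q\OO)^\times\times I.
\]
Each $y$ here is integral at the primes dividing $q$, so $\Psi(sy)$ is defined even if $\fh$ is not coprime to $q$. A change of the variable $y$ shows that $\Theta_\fh$ is a function on $\mathcal C$. It is smooth and compactly supported, and $\Theta_\fh(1,1,\fd)=W(\fd\fh)$ for integral $\fd$.

The function $\Theta_\fh$ is supported on the coset of $\mathcal C_0$ on which $\fd\fh$ is principal. On this coset it is the sum over $\OO^\times$ of a translate of $\Phi\otimes\Psi$. Let $\partial$ be a fixed invariant differential operator of order at most $n+1$. Unfolding the sum over units gives
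\[
\|\partial\Theta_\fh\|_{L^1(\mathcal C)}\ll\int_{K_\R^\times}\abs{\partial\Phi(t)}\frac{dt}{\abs{N(t)}}\ll H^{n+1},
\]
uniformly in $\fh$. In the last step we used that the invariant vector fields have coefficients $O(X)$ on $\alpha(\B)$, and that $\alpha(\B)$ has Haar measure $O(1)$ because $\B$ is regular. Integration by parts now gives
\[
\abs{\widehat\Theta_\fh(\xi)}\leq M(\xi):=C'H^{n+1}(1+\|\xi\|)^{-n-1},
\]
with $C'$ independent of $\fh$. The lemma follows from Fourier inversion, with $d\mu=M\,d\xi$ and $c_\fh=\widehat\Theta_\fh/M$.
\end{proof}

\subsection{Points with marked norm}
We call a function $g$ on integral ideals multiplicative if $g(\OO)=1$ and $g(\fd\fh)=g(\fd)g(\fh)$ whenever $\fd$ and $\fh$ have coprime norms.

\begin{prop}\label{marked}
Let $A$ be sufficiently large in terms of $n$ and $E$, and let $J_0$ and $w$ be as in Theorem \ref{hughes}. Uniformly for regular boxes $\B$ and multiplicative $g$ with $\abs g\leq1$,
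\[
\sum_{\substack{x\in\B\\ k(x)\text{ marked}}}g(\alpha(x)\OO)\,(\Lambda-\Lambda_w)(\abs{F(x)})\ll\frac{\vol(\B)}{L^2}.
\]
\end{prop}
\begin{proof}
Put
\[
A_0=nE+2,\qquad A_1=(n+1)(A_0+1),\qquad A_2=A_0+A_1+4n^2+2,
\]
and let $A\geq A_0+A_1+A_2+1$. These exponents do not depend on $J_0$, although the implied constants will. It is enough to bound the sum by $O(X^nL^{-A_0})$. Replacing $F$ by $-F$ if necessary, we may assume that $F>0$ on $\B$. Then \eqref{linear} reads $uF(x)+\nu=\abs vk(x)$.

Let $H=L^{A_0+1}$. Choose $\Phi$ as in Lemma \ref{separation}, with $0\leq\Phi\leq1$, such that $\Phi(\alpha(x))=1$ for all $x\in\B$ at distance at least $X/H$ from the boundary. There are $O(X^n/H)$ other points in $\B$, and $\Lambda-\Lambda_w\ll L$. So we may insert the weight $\Phi(\alpha(x))$, and the sum becomes
\begin{equation}\label{smoothed}
\sum_{Y<m\leq2Y}(\Lambda-\Lambda_w)(m)\,R\Bigl(\frac{um+\nu}{\abs v}\Bigr),\qquad R(k)=\mathbf 1_{k\text{ marked}}\sum_{N\fn=k}g(\fn)W(\fn).
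\end{equation}
Here and below, arithmetic functions vanish off the positive integers.

For $d$ coprime to $q$ and for all $h\geq1$ define
\[
\lambda_\xi(d)=\sum_{N\fd=d}g(\fd)\xi(\fd),\qquad \gamma_\xi(h)=\mathbf 1_{\tau_n(h)\leq L^{A_2}}\sum_{N\fh=h}g(\fh)c_\fh(\xi).
\]
Then $\lambda_\xi$ is multiplicative, $\abs{\lambda_\xi}\leq\tau_n$, and $\abs{\gamma_\xi}\leq\min(\tau_n,L^{A_2})$. Put
\[
R^*(k)=\sum_{\abs T=J_0}\int_{\widehat{\mathcal C}}\ \sum_{\substack{dh=k\\ d\in\mathcal A_T}}\lambda_\xi(d)\gamma_\xi(h)\psi_T(h)\,d\mu(\xi).
\]
Suppose that $\tau_{2n}(k)\leq L^{A_2}$ and that $k$ is not divisible by the square of a band prime. Then in each term $\tau_n(h)\leq L^{A_2}$ and $(d,h)=1$, so an ideal of norm $k$ is uniquely a product of ideals of norms $d$ and $h$. Lemma \ref{separation} and \eqref{marks} show that $R(k)=R^*(k)$.

There are at most $J^{J_0}\ll L$ sets $T$, and $\mu$ has mass $O(L^{A_1})$. Together with \eqref{multiplicity} this gives $R(k),R^*(k)\ll L^{A_1+1}\tau_{2n}(k)$ for every $k$. The sum of $\tau_{2n}(k)$ over the $k\ll X^n$ excluded above is
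\[
\ll L^{-A_2}\sum_{k\ll X^n}\tau_{2n}(k)^2+\sum_{\ell>e^{t_1}}\frac{X^nL^{2n}}{\ell^2}\ll X^nL^{4n^2-A_2}.
\]
Hence replacing $R$ by $R^*$ changes \eqref{smoothed} by $O(X^nL^{-A_0})$.

Now fix $T$ and $\xi$. Every $d\in\mathcal A_T$ is coprime to the denominator of $v$. So if $dh=(um+\nu)/\abs v$, then $h'=\abs vh=(um+\nu)/d$ is an integer. The inner sum in $R^*((um+\nu)/\abs v)$ therefore equals
\[
n^{J_0}L^{A_2}\sum_{\substack{dh'=um+\nu\\ d\in\mathcal A_T}}\lambda(d)\gamma(h'),
\]
where $\lambda(\ell)=\lambda_\xi(\ell)/n$ and $\gamma(h')=L^{-A_2}(\gamma_\xi\psi_T)(h'/\abs v)$. These coefficients satisfy the hypotheses of Theorem \ref{hughes}. We apply it, sum over $T$ and integrate over $\xi$. The result is $O(L^{1+A_1+A_2}\,YL^{-A})=O(X^nL^{-A_0})$.
\end{proof}

\subsection{Points with unmarked norm}
From now on $A$ is fixed as in Proposition \ref{marked}.

\begin{lem}\label{unmarked}
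Let $\B$ be regular, fix $s\geq12$, and let $z$, $\Omega_\ell$ and $V$ be as in Lemma \ref{sieve}. Assume that for every band prime the set $\{x:\ell\mid k(x)\}\setminus\Omega_\ell$ has density $b(\ell)/\ell+O(\ell^{-2})$, where $b(\ell)$ is a fixed function with mean $b$. Then the number of $x\in\B$ that lie in no $\Omega_\ell$ and have $k(x)$ unmarked is
\[
\ll\vol(\B)\,V\,L^{-b\eta_0}(\log L)^{J_0}.
\]
\end{lem}
\begin{proof}
For each such $x$ there is a set $T$ with $\abs T<J_0$ such that $k(x)$ has no prime factor in the bands $\mathcal P_i$ with $i\notin T$. There are $O((\log L)^{J_0})$ choices for $T$. Fix one. For each prime $\ell$ in the bands outside $T$, add the set $\{x:\ell\mid k(x)\}$ to $\Omega_\ell$. We have
\[
\sum_{\ell\in\mathcal P_i}\frac{b(\ell)}\ell=b\log\beta+O(1/t_i),\qquad\sum_i\frac1{t_i}\ll1.
\]
So this multiplies $V$ by $O(\beta^{-b(J-J_0)})$, which is $O(L^{-b\eta_0})$ by \eqref{eta0}. Now apply Lemma \ref{sieve}.
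\end{proof}

\subsection{Counting with multiplicity}
\begin{proof}[Proof of Theorem \ref{thm:BH}]
Choose the band parameters so that $\eta_0>1/2-\e$, and let $E=D+2$. Divide $\B$ into boxes with sides between $XL^{-E}$ and $2XL^{-E}$. Each box that is not regular lies in one of the $n$ sets $\abs{\sigma(\alpha(x))}\ll XL^{-D-1}$. As $\sigma(\alpha(x))$ is a non-constant affine function, these sets meet $\B$ in volume $O(\vol(\B)/L)$. By \eqref{upper} such boxes contribute $O(\vol(\B)/L)$ to each side of the formula. We may therefore assume that $\B$ is regular.

Apply Lemma \ref{sieve} with $z=w$ and $\Omega_\ell=\{x:\ell\mid F(x)\}$. Using \eqref{omega} and $w\gg L$ we find
\begin{align*}
\sum_{x\in\B}\Lambda_w(\abs{F(x)})&=\vol(\B)(1+O(1/L))\prod_{\ell\leq w}\frac{1-\omega(\ell)}{1-1/\ell}\\
&=\vol(\B)(\mathfrak S(F)+O(1/L)).
\end{align*}
By Proposition \ref{marked} with $g=1$, it only remains to bound the contribution of the points with $k(x)$ unmarked, both for $\Lambda$ and for $\Lambda_w$.

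We use Lemma \ref{unmarked} with $s=12$. For $\Lambda$ we take $\Omega_\ell=\{x:\ell\mid F(x)\}$ for all $\ell\leq z$. Then $V\ll1/L$, each surviving point has weight $O(L)$, and the other points are covered by \eqref{powers}. For $\Lambda_w$ we take the same sets for $\ell\leq w$, and $\Omega_\ell=\emptyset$ for $\ell>w$. Then $V\ll1/\log w$ and the weights are $O(\log w)$. In both cases, at a band prime the set $\{x:\ell\mid k(x)\}$ is disjoint from $\Omega_\ell$ and has density $r_K(\ell)/\ell+O(\ell^{-2})$. Thus $b=r\geq1$, and both contributions are
\[
\ll\vol(\B)L^{-\eta_0}(\log L)^{J_0}\ll\vol(\B)L^{-1/2+\e}.\qedhere
\]
\end{proof}

\subsection{Counting without multiplicity}
The weight $g$ in Proposition \ref{marked} allows us to prescribe which small prime ideals may divide $\alpha(x)$. By the $\ell$-part of an ideal we mean the product of its prime power factors above $\ell$.

\begin{prop}\label{lower}
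Let $F$ satisfy the hypotheses of Theorem \ref{thm:order}. For each good $\ell$ let $S_\ell$ be a set of prime ideals of norm $\ell$, and assume that $\abs{S_\ell}$ has mean $b>0$. There is a constant $s$ such that for all large $X$ there is a set of $\gg X^nL^{b-2}$ points $x\in[-X,X]^n$ with the following properties.
\begin{enumerate}
\item $F(x)$ is prime and $k(x)\neq0$.
\item The ideals $\alpha(x)\OO$ are distinct.
\item For good $\ell\leq X^{1/s}$, the $\ell$-part of $\alpha(x)\OO$ is trivial or belongs to $S_\ell$.
\item For $\ell>X^{1/s}$ we have $\ell^2\nmid k(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal U\subseteq[-1,1]^n$ be a small fixed cube around a point where the part of $F$ of degree $n$ is positive. We take it so small that for large $X$, all $x,x'\in X\mathcal U$ and all $\sigma$,
\[
F(x)>0,\qquad\abs{\sigma(\alpha(x))}\gg X,\qquad\abs{\sigma(\alpha(x))/\sigma(\alpha(x'))-1}<1.
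\]
If $\alpha(x)/\alpha(x')$ is a unit, then $\alpha(x)/\alpha(x')-1$ is an algebraic integer whose norm is less than $1$ in absolute value, so $x=x'$. Thus (2) holds on $X\mathcal U$. Divide $X\mathcal U$ into regular boxes with $E=2$, and let $\B$ be one of them.

Let $g$ be the indicator function of the ideals satisfying (3). It is multiplicative. For $\ell\leq z=X^{1/s}$ let $\Omega_\ell$ consist of the $x$ for which (3) fails at $\ell$, together with the $x$ with $\ell\mid F(x)$ in case $\ell\leq w$. These conditions depend only on $x\bmod\ell^2$. For good $\ell$, the $x$ with $\ell^2\mid k(x)$ have density $O(\ell^{-2})$, and so
\[
\theta(\ell)=\frac{r_K(\ell)-\abs{S_\ell}+\mathbf 1_{\ell\leq w}}\ell+O(\ell^{-2}).
\]
We have $\theta(\ell)<1$ for every $\ell$. For bad $\ell$ this holds because $F$ has no fixed prime divisor. For good $\ell$ it holds because $\ell\geq3$, so that some unit of $\OO/\ell\OO$ has norm different from $\nu/v$. Hence $V\asymp(\log z)^{b-1}/\log w$.

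Fix $s$ so large that Lemma \ref{sieve} leaves at least $\frac12\vol(\B)V$ points. Lemma \ref{unmarked} applies with $b(\ell)=\abs{S_\ell}$, and shows that only $o(\vol(\B)V)$ of them have $k(x)$ unmarked. Therefore
\[
\sum_{\substack{x\in\B\\ k(x)\text{ marked}}}g(\alpha(x)\OO)\Lambda_w(F(x))\gg\vol(\B)L^{b-1}.
\]
By Proposition \ref{marked} the same bound holds with $\Lambda$ in place of $\Lambda_w$. Summing over the boxes and using \eqref{powers}, we obtain $\gg X^nL^{b-2}$ points satisfying (1)--(3). By \eqref{multiplicity}, only $O(X^{n+\e}/z)$ of them fail (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
If a large prime $p$ is represented by $F$, then $up+\nu$ is $\abs v$ times the norm of an integral ideal. So no good prime with $r_K(\ell)=0$ divides $up+\nu$ exactly once. The upper bound follows from Theorem \ref{NT}, applied to the multiplicative function that is $0$ at these primes and $1$ at all other prime powers.

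For the lower bound, use the Chinese remainder theorem to choose $x_0$ with $k(x_0)\neq0$ and $F(x_0)$ coprime to all bad primes. Let $Q$ be a large power of the product of the bad primes. The polynomial $F(x_0+Qx)$ satisfies the same hypotheses as $F$ and has the same bad primes. After passing to it, we may assume that for every bad $\ell$ the $\ell$-part of $\alpha(x)\OO$ is independent of $x$.

Let $S_\ell$ consist of one prime ideal of norm $\ell$ if there is one, and be empty otherwise. Then $b=\delta_K$. Apply Proposition \ref{lower}, with $X$ a small constant times $Y^{1/n}$. It gives $\gg Y(\log Y)^{\delta_K-2}$ points at which $F(x)$ is a prime $p\leq Y$. The prime $p$ determines $k(x)$, and by (3) it therefore determines the $\ell$-part of $\alpha(x)\OO$ for all $\ell\leq X^{1/s}$. There are $O(1)$ larger primes dividing $k(x)$, and by (4) there are at most $n$ possible $\ell$-parts for each of them. By (2), each $p$ comes from $O(1)$ of our points.
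\end{proof}

\section{The case of polynomial congruences}\label{sec:roots}
Let $K$ be the field generated by a root of $f$. Its discriminant divides $\Delta$, and by the Dedekind--Kummer theorem $\rho(\ell)=r_K(\ell)$ for $\ell\nmid\Delta$. So $\rho(\ell)$ has mean $1$ and $\sqrt{\rho(\ell)}$ has mean $1-\eta$. The function $\rho$ is multiplicative, and it is bounded on prime powers by Hensel's lemma. In particular $\rho^2\leq\tau_C$ for some $C$.

\subsection{Counting roots over shifted primes}
\begin{proof}[Proof of \eqref{root-count}]
The upper bound follows from Theorem \ref{NT}. For the lower bound put $m_0=p_0+\nu$ and $Q=\abs{\nu m_0\Delta}$, and note that $p_0\nmid Q$. Let $e_1,\dots,e_n$ be an integral basis of $K$, and consider the shifted norm form
\[
F(x)=m_0N\bigl(1+Q(x_1e_1+\dots+x_ne_n)\bigr)-\nu.
\]
Its bad primes are the prime divisors of $Q$. Since $F\equiv p_0\bmod Q$, it has no fixed prime divisor. Its part of degree $n$ is positive when $\sum x_ie_i=1$.

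Apply Proposition \ref{lower} with $S_\ell$ the set of all prime ideals of norm $\ell$, so that $b=1$. We obtain $\gg Y/\log Y$ points for which $F(x)$ is a prime $p\leq Y$. For these points $p+\nu=m_0k(x)$, where $k(x)$ is squarefree and coprime to $Q$. Hence
\[
\rho(p+\nu)=\rho(m_0)\,r_K(k(x))\geq r_K(k(x)).
\]
The ideals $\alpha(x)\OO$ are distinct, so the right-hand side is at least the number of our points that give the prime $p$. Summing over $p$ proves the lower bound.
\end{proof}

\subsection{Analysis of the Weyl sums}
Write $e(t)=e^{2\pi it}$ and
\[
S(j;m)=\sum_{\substack{t\bmod m\\ f(t)\equiv0\bmod m}}e(jt/m).
\]
We need two facts, both used by Hooley \cite{Hooley}. If $(m_1,m_2)=1$, the Chinese remainder theorem gives
\begin{equation}\label{twisted}
S(j;m_1m_2)=S(j\overline{m_2};m_1)\,S(j\overline{m_1};m_2),
\end{equation}
where the bars denote inverses modulo $m_1$ and $m_2$ respectively. By orthogonality, $m^{-1}\sum_{b\bmod m}\abs{S(jb;m)}^2$ counts the pairs of roots with $j(t-t')\equiv0\bmod m$. Hence
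\begin{equation}\label{meansquare}
\sum_{b\bmod m}\abs{S(jb;m)}^2\leq m\,\rho(m)\,(j,m).
\end{equation}

\begin{prop}\label{weyl}
Uniformly for $j\geq1$ we have
\[
\sum_{-\nu<p\leq Y}\abs{S(j;p+\nu)}\ll\frac{j^\e\,Y}{(\log Y)^{1+\eta-\e}}.
\]
\end{prop}
\begin{proof}
Define $y$ by $\log y=\log Y/(\log\log Y)^2$. Write $m=p+\nu=m_1m_2$, where $m_1$ has only prime factors up to $y$ and $m_2$ has only larger ones. The primes $p\leq y$ make a negligible contribution. By Rankin's trick, the number of integers $m\leq2Y$ with $m_1>Y^{1/4}$ is at most
\[
2Y\cdot Y^{-1/(4\log y)}\prod_{\ell\leq y}\bigl(1-\ell^{-1+1/\log y}\bigr)^{-1}\ll Y(\log Y)\,e^{-(\log\log Y)^2/4}.
\]
Since $\sum_{m\leq2Y}\rho(m)^2\ll Y(\log Y)^{C}$, Cauchy's inequality shows that these $m$ are negligible too. We may also omit the terms with $\rho(m_1)=0$.

By \eqref{twisted} we have $\abs{S(j;m)}\leq\abs{S(j\overline{m_2};m_1)}\rho(m_2)$. So the remaining primes contribute at most $(\Sigma_1\Sigma_2)^{1/2}$, where
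\[
\Sigma_1=\sum_p\rho(m_1)^{1/2}\rho(m_2)^2,\qquad\Sigma_2=\sum_p\frac{\abs{S(j\overline{m_2};m_1)}^2}{\rho(m_1)^{1/2}},
\]
and both sums run over these primes. The summand in $\Sigma_1$ is a multiplicative function of $m$, bounded by $\tau_C$. Theorem \ref{NT} gives
\[
\Sigma_1\ll\frac Y{\log Y}(\log y)^{-\eta}\Bigl(\frac{\log Y}{\log y}\Bigr)^{n^2}\ll\frac Y{(\log Y)^{1+\eta-\e}}.
\]

In $\Sigma_2$ we fix $m_1\leq Y^{1/4}$ and the class $b$ of $m_2$ modulo $m_1$, with $1\leq b\leq m_1$. Then $m_2=b+m_1t$ with $0\leq t\leq2Y/m_1^2$, and neither $m_2$ nor $m_1m_2-\nu$ has a prime factor up to $y$. For each $\ell\leq y$ with $\ell\nmid2\nu m_1$, this excludes two classes of $t$ modulo $\ell$. By Lemma \ref{sieve} in dimension one, the number of possible $t$ is
\[
\ll\frac Y{m_1^2}\prod_{\substack{\ell\leq y\\ \ell\nmid2\nu m_1}}\Bigl(1-\frac2\ell\Bigr)\ll\frac{Y(\log\log Y)^2}{m_1^2(\log y)^2}.
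\]
Summing over $b$ with \eqref{meansquare}, and then over $m_1$, we get
\[
\Sigma_2\ll\frac{Y(\log\log Y)^2}{(\log y)^2}\prod_{\ell\leq y}\ \sum_{i\geq0}\frac{\rho(\ell^i)^{1/2}(j,\ell^i)}{\ell^i}.
\]
If $\ell\nmid j$, the factor at $\ell$ is $1+\sqrt{\rho(\ell)}/\ell+O(\ell^{-2})$. If $\ell$ divides $j$ exactly $k\geq1$ times, it is $O(k)$. The product is therefore $O(j^\e(\log y)^{1-\eta})$, and $\Sigma_2\ll j^\e Y(\log Y)^{-1-\eta+\e}$.
\end{proof}

\subsection{Equidistribution over shifted primes}
\begin{proof}[Proof of \eqref{root-disc}]
The Erd\H os--Tur\'an inequality gives
\[
\rho(m)\mathcal D(m)\ll\frac{\rho(m)}{\log Y}+\sum_{j\leq\log Y}\frac{\abs{S(j;m)}}j.
\]
We sum this over $m=p+\nu$ with $p\leq Y$. The first term contributes $O(Y/(\log Y)^2)$ by Theorem \ref{NT}, and the second contributes $O(Y(\log Y)^{-1-\eta+2\e})$ by Proposition \ref{weyl}. Since $\eta<1$ and $\e$ is arbitrary, this proves \eqref{root-disc}.
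\end{proof}

Dividing \eqref{root-disc} by \eqref{root-count}, we see that the fractions \eqref{roots} with $m=p+\nu$ and $p\leq Y$ have discrepancy $O((\log Y)^{-\eta+\e})$. This completes the proof of Theorem \ref{thm:roots}.

\end{document}
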